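\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[colorlinks]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{claim}[thm]{Claim}
\newtheorem{obs}[thm]{Observation}

\begin{document}
\title{Girth, Minimum Degree and Chromatic Number}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
How dense a subgraph of girth at least $g$ must a graph of very large chromatic number contain? We show that the average degree which can be guaranteed lies between $2+6/g$ and $2+600/\sqrt g$, and that the same holds if only large minimum degree is assumed. In particular, large chromatic number does not force a subgraph of large girth and minimum degree three. This refutes the weakest common form of the girth conjectures of Thomassen and of Erd\H{o}s and Hajnal.\\
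The upper bound comes from a stronger statement. For every $\varepsilon>0$ there is $p$ such that, for every $s$, there are graphs of arbitrarily large chromatic number in which every subgraph of average degree above $2+\varepsilon$ contains a subdivision of $K_{s,s}$ with paths of length at most $p$.
\end{abstract}

\maketitle

\section{Introduction}

Suppose that a graph has very large minimum degree. How dense a subgraph of girth at least $g$ is it bound to contain? Let $d(g)$ be the supremum of the numbers $d$ such that every graph of sufficiently large minimum degree has a subgraph of girth at least $g$ and average degree at least $d$. Define $d_\chi(g)$ in the same way, with chromatic number in place of minimum degree. A graph of large chromatic number has a subgraph of large minimum degree, so $d(g)\le d_\chi(g)$.

Dvo\v{r}\'ak, van Hintum, Shaw and Tiba \cite{DHST} bounded the radius of graphs of given girth and minimum degree. They tied the sharpness of their bound to the girth conjecture of Erd\H{o}s, which concerns the densest subgraphs of large girth in a complete graph. The question above asks what survives when the complete graph is replaced by an arbitrary host.

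Thomassen \cite{Tho} conjectured in 1983 that $d(g)=\infty$ for all $g$. K\"uhn and Osthus \cite{KO} proved this for $g\le 6$; see \cite{MPS} for better bounds. The conjecture also holds for hosts whose maximum degree is not too large in terms of their average degree \cite{DKMR,JS}. The cases $g\geq 7$ are recorded as open in \cite{CJPS}. Erd\H{o}s and Hajnal \cite{Erd} conjectured that large chromatic number forces a subgraph of large girth and large chromatic number. This was recently disproved by Kohlmeyer and Kruer, whose graphs have large chromatic number while their $C_4$-free subgraphs do not; see Nguyen and Walczak \cite{NW}. By \cite{KO}, those graphs still have $C_4$-free subgraphs of large average degree.

Either conjecture would imply that $d_\chi(g)=\infty$ for all $g$. Our first result is that $d(g)$ and $d_\chi(g)$ both tend to $2$, the average degree of a cycle.

\begin{thm}\label{bounds}
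For every $g>32$,
$$2+\frac6g\le d(g)\le d_\chi(g)\le 2+\frac{600}{\sqrt g}.$$
\end{thm}

The upper bound follows from our main theorem, which forces much more than a short cycle. Write $K_{s,s}^{(q)}$ for the graph obtained from $K_{s,s}$ by replacing every edge with a path of length $q$. Thus $K_{2,2}^{(q)}$ is a cycle of length $4q$.

\begin{thm}\label{main}
Let $L$ be a power of $2$, and let $k,s\ge2$. There is a graph of girth greater than $L$ and chromatic number at least $k$ in which every subgraph of average degree greater than $2+52/L$ contains $K_{s,s}^{(q)}$ for some $q\le 8L^2$.
\end{thm}

The bound on $q$ depends on neither $k$ nor $s$. Recall that a class of graphs is \emph{nowhere dense} \cite{NO} if for every $p$ there is $t$ such that no member contains a subdivision of $K_t$ whose paths have length at most $p$. A sequence of graphs with girth tending to infinity is an example.

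\begin{cor}\label{cons}
\leavevmode
\begin{enumerate}
\item[(i)] There are graphs of arbitrarily large chromatic number with no subgraph of minimum degree at least $3$ and girth greater than $2^{17}$.
\item[(ii)] For all $\gamma,j\ge1$ there is $g$ with the following property. There are graphs of girth at least $\gamma$ and arbitrarily large chromatic number in which every subgraph of girth at least $g$ has a homomorphism to $C_{2j+1}$.
\item[(iii)] For every $\varepsilon>0$ there is a class of graphs, closed under subgraphs and of unbounded chromatic number, in which every nowhere dense subclass has only finitely many members of average degree above $2+\varepsilon$.
\end{enumerate}
\end{cor}

The degree $3$ in (i) is best possible, since large minimum degree forces long cycles. Part (ii) shows that the Erd\H{o}s--Hajnal conjecture fails however large a girth is assumed of the host. Part (iii) shows that even replacing large girth by nowhere denseness does not rescue either conjecture. We have not determined the order of $d(g)-2$ within the range given by Theorem \ref{bounds}, and we make no progress on the girth conjecture of Erd\H{o}s.

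Several ingredients have earlier sources. Proposition \ref{random} is a variant of the random construction of Pyber, R\"odl and Szemer\'edi \cite{PRS}, which also underlies the examples in \cite{MPS} and \cite{NW}. We raise the chromatic number by Tutte's construction \cite{Des}. The recursion in Proposition \ref{attach} is in the spirit of the partite construction of Ne\v{s}et\v{r}il and R\"odl \cite{NR}. The main new ingredient is Proposition \ref{product}.

Section \ref{strategy} identifies a property of graphs that gives the required bound on subgraphs. Section \ref{construction} constructs graphs with this property and proves Theorem \ref{main}. Section \ref{general} proves Theorem \ref{bounds} and Corollary \ref{cons}.

\section{Strategy}\label{strategy}

In this section and the next, fix $s\ge2$ and $L=2^m$, and put $\alpha=1-\frac1{2s}$. Call a graph \emph{$p$-free} if it contains no $K_{s,s}^{(q)}$ with $q\le p$. For a graph $H$ with $|H|$ vertices, $e(H)$ edges and components $C_1,\dots,C_n$, let
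$$\beta(H)=e(H)-|H|+n,\qquad \Phi(H)=\sum_{i=1}^n\max\left\{\frac{|C_i|}{L}-1,\,0\right\}.$$
Some elementary facts about these quantities are collected in Appendix \ref{app}.

We build our graph in levels, and follow the growth of $\beta(H)$ for a subgraph $H$. New vertices of moderate degree will increase $\beta$ only by merging large components, and $\Phi$ pays for this. New vertices of very large degree will create a copy of $K_{s,s}^{(q)}$, unless most of their edges are attached far apart.

A \emph{layered graph} is a graph whose vertices have \emph{levels} in $\{0,1,2,\dots\}$, with no edge between two vertices of the same positive level. Each vertex $v$ of positive level also has a \emph{threshold} $\theta(v)\ge2$. If an edge has an end of positive level, we call its higher end its \emph{top} and its lower end its \emph{foot}. The level of the edge is the level of its top.

Let $H$ be a subgraph of a layered graph. Write $H_{<i}$ for the subgraph of $H$ induced by the levels below $i$, and $H_0$ for $H_{<1}$. A vertex $v$ of positive level is \emph{heavy} if it is the top of more than $\theta(v)$ edges of $H$, and these edges are then also called \emph{heavy}. A heavy edge of level $i$ is
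\begin{itemize}
\item \emph{anchored} if its foot lies in a component of $H_{<i}$ with at least $L$ vertices;
\item \emph{$\lambda$-crowded} if its foot is within distance $\lambda$, in $H_{<i}$, of the foot of another heavy edge of level at most $i$.
\end{itemize}
Let $h(H)$, $a(H)$ and $c_\lambda(H)$ count the heavy, anchored and $\lambda$-crowded edges. A layered graph is \emph{$(p,\eta)$-good} if every subgraph $H$ satisfies the following.
\begin{enumerate}
\item[(G1)] $\beta(H)-\beta(H_0)\le 24\big(\Phi(H)-\Phi(H_0)\big)+a(H)$.
\item[(G2)] For every integer $\lambda\ge0$, if $H$ is $p(\lambda+2)$-free, then $c_\lambda(H)\le\eta\, h(H)$.
\end{enumerate}
Goodness passes to subgraphs and to disjoint unions. It is also unaffected by relabelling the positive levels in an order-preserving way.

\begin{lemma}\label{count}
Let $G$ be $(4L,\eta)$-good, where $\eta=1/(L+26)$, and suppose that $G_0$ has no edges. Then $G$ has girth greater than $L$, and every $8L^2$-free subgraph of $G$ has average degree at most $2+52/L$.
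\end{lemma}

\begin{proof}
For every subgraph $H$ we have $\beta(H)\le24\Phi(H)+a(H)$. A cycle has no heavy edges and has $\beta=1$. It therefore has $\Phi>0$, and so has more than $L$ vertices.

Let $H$ be $8L^2$-free, and put $\lambda=2L-2$. By (G2), at most $\eta\,e(H)$ edges are $\lambda$-crowded. For each anchored edge that is not $\lambda$-crowded, say of level $i$, choose a connected subgraph of $H_{<i}$ with exactly $L$ vertices that contains its foot. If two of these subgraphs met, then the edge of higher level (or either edge, if the levels agree) would be $\lambda$-crowded. So they are disjoint, and $a(H)\le |H|/L+\eta\,e(H)$. Since $\Phi(H)\le|H|/L$,
$$e(H)\le|H|+\beta(H)\le\left(1+\frac{25}L\right)|H|+\eta\,e(H).$$
This rearranges to $e(H)\le(1+26/L)|H|$.
\end{proof}

The next lemma lets us stack many good graphs while losing only a factor of $2$.

\begin{lemma}\label{stack}
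Let the positive levels of a layered graph $G$ be split into intervals $I_1<\dots<I_r$. Obtain $G^{(j)}$ from $G$ by deleting all vertices with level above $I_j$ and resetting all levels below $I_j$ to $0$. If each $G^{(j)}$ is $(p,\eta)$-good and all thresholds are at least $r/\eta$, then $G$ is $(2p,2\eta)$-good.
\end{lemma}

\begin{proof}
Let $H\subseteq G$, and let $H^{(j)}$ be the corresponding subgraph of $G^{(j)}$. An edge with level in $I_j$ is heavy, or anchored, in $H^{(j)}$ exactly when it is so in $H$. The level $0$ part of $H^{(j)}$ is the graph $H^{(j-1)}$, or $H_0$ if $j=1$. Summing (G1) over $j$ gives (G1) for $H$.

Now let $H$ be $2p(\lambda+2)$-free, and put $\lambda'=2\lambda+2$. Then every $H^{(j)}$ is $p(\lambda'+2)$-free, so
$$\sum_j c_{\lambda'}(H^{(j)})\le\eta\,h(H).$$
Let $e$ be a $\lambda$-crowded edge of $H$ with level $i\in I_j$, and choose a heavy edge $e'$ that witnesses this. If the level of $e'$ is in $I_j$, then $e$ is $\lambda'$-crowded in $H^{(j)}$. Otherwise assign $e$ to the pair $(v,j)$, where $v$ is the top of $e'$. In this case the foot of $e$ is within distance $\lambda+1$ of $v$ in $H_{<i}$.

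Among the edges assigned to a given pair $(v,j)$, pick one of lowest level. It witnesses that all the others are $\lambda'$-crowded in $H^{(j)}$. There are at most $\eta\,h(H)/r$ heavy vertices, and hence at most $\eta\,h(H)$ pairs. Thus $c_\lambda(H)\le2\eta\,h(H)$.
\end{proof}

\section{The construction}\label{construction}

A \emph{code} on a finite set $T$ of \emph{types} is a finite nonempty set $Y$ of \emph{points}, together with one partition of $Y$ for each type. The parts are called \emph{blocks}, and blocks of different types are regarded as distinct. The code is \emph{$M$-large} if every block has at least $M$ points. Let $I(Y)$ be the incidence graph between points and blocks. A subgraph of $I(Y)$ is \emph{light} if each of its blocks $b$ has degree at least $2$ and at most $|b|^\alpha$.

Given a graph $B$ with $T\subseteq V(B)$, form $B[Y]$ as follows. Take disjoint copies $B_y$ of $B$, one for each $y\in Y$. For every block $b$, of type $t$ say, add a \emph{new vertex} adjacent to the copies of $t$ in the graphs $B_y$ with $y\in b$. A \emph{standard layering} of $B[Y]$ gives level $0$ to the copies of $B$, and gives each new vertex $b$ a positive level and the threshold $|b|^\alpha$.

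Theorem \ref{main} rests on three propositions, each of which is used to prove the next.

\begin{prop}\label{random}
For all $T$ and $M$ there is an $M$-large code $Y$ on $T$ such that every light subgraph of $I(Y)$ with $u$ points has at most $6u$ edges.
\end{prop}

\begin{prop}\label{product}
For all $T$, $M$ and $\eta>0$ there is an $M$-large code $Y$ on $T$ with the following properties.
\begin{enumerate}
\item[(a)] Every light subgraph of $I(Y)$ with $u\ge1$ points has at most $24(u-1)$ edges.
\item[(b)] Let $W\subseteq Y$, and let $\mathcal B$ be the set of blocks of two given distinct types that meet $W$. If $|W|>\eta\sum_{b\in\mathcal B}|b|^\alpha$, then $W\cup\mathcal B$ spans a copy of $K_{s,s}^{(4)}$ in $I(Y)$ whose branch vertices are blocks.
\end{enumerate}
\end{prop}

\begin{prop}\label{attach}
Let $0\le j\le m$. Let $B$ be a graph, and let $T\subseteq V(B)$ have pairwise distances at least $2^{m-j}$. For all $M\geq 3$ and $\eta>0$ there is an $M$-large code $Y$ on $T$ such that $B[Y]$ has a $(2^{j+1},\eta)$-good standard layering.
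\end{prop}

We deduce the theorem first, and then devote one subsection to each proposition.

\begin{proof}[Proof of Theorem \ref{main} assuming Proposition \ref{attach}]
Put $\eta=1/(L+26)$. We construct layered graphs $G_1,\dots,G_k$ with $\chi(G_i)\ge i$, starting from a single vertex of level $0$.

Given $G_i$, let $N=i|G_i|$ and $B=K_N$. Apply Proposition \ref{attach} with $j=m$ and $T=V(B)$. We get an $M$-large code $Y$ and a $(2L,\eta/2)$-good standard layering of $B[Y]$, where we choose $M$ so that $M^\alpha\ge2k/\eta$ and $M>N2^N\ln i$. Independently for each $y\in Y$, choose a uniformly random set $S_y\subseteq V(B_y)$ of size $|G_i|$. Delete everything in $B_y$ except for one copy of $G_i$ on $S_y$. Call the resulting subgraph of $B[Y]$ $G_{i+1}$.

Fix a colouring of the new vertices with $i$ colours. In $B[Y]$, each vertex of $B_y$ has exactly one new neighbour, and at least $|G_i|$ of these $N$ neighbours have the same colour. So with probability at least $2^{-N}$, all new neighbours of $S_y$ have the same colour. The probability that this happens for no $y$ is at most $\exp(-2^{-N}|Y|)$. There are at most $i^{N|Y|/M}$ colourings. By the choice of $M$, we can therefore fix the sets $S_y$ so that it happens for some $y$ in every colouring. A proper $i$-colouring of $G_{i+1}$ would then use at most $i-1$ colours on some copy of $G_i$. Hence $\chi(G_{i+1})\ge i+1$.

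Give the copies of $G_i$ their own levels and thresholds, and shift the levels of the new vertices above all of these. Split the positive levels of $G_k$ into $k-1$ intervals, one for each step. In the notation of Lemma \ref{stack}, the graph $G_k^{(i)}$ is a disjoint union of copies of a subgraph of the graph $B[Y]$ from step $i$. So it is $(2L,\eta/2)$-good, and $G_k$ is $(4L,\eta)$-good. No edge of $G_k$ joins two vertices of level $0$, and Lemma \ref{count} completes the proof.
\end{proof}

\subsection{Proof of Proposition \ref{random}}

We use random partitions on widely separated scales.

\begin{proof}[Proof of Proposition \ref{random}]
Let $T=\{1,\dots,r\}$. Choose an integer $\Delta_1\ge\max\{M,r2^{r+6}\}$, and put $\Delta_{t+1}=\Delta_t^{8s}$ and $n=\Delta_r$. Independently for each type $t$, order an $n$-element set $Y$ uniformly at random and cut it into consecutive blocks of size $\Delta_t$. For $U\subseteq Y$, let $f_t(U)$ be $|U|$ minus the number of blocks of type $t$ that meet $U$.

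\begin{claim}\label{sparse}
With positive probability, $\sum_{t\le j}f_t(U)<2|U|$ for all $j$ and all $U$ with $1\le|U|\le n/\Delta_j^3$.
\end{claim}

\begin{proof}[Proof of Claim \ref{sparse}]
Fix $j$ and a set $U$ of size $u\le n/\Delta_j^3$. Expose the positions of its points in the first $j$ orders one at a time. The sum counts the exposures that land in a block already containing an exposed point. There are at most $ru$ exposures. Given the past, each of them lands in such a block with probability at most $u\Delta_j/(n-u)\le2u\Delta_j/n$. So the probability that the inequality fails for this $j$ and some $U$ of size $u$ is at most
$$\left(\frac{en}u\right)^u2^{ru}\left(\frac{2u\Delta_j}n\right)^{2u}=\left(\frac{e\,2^{r+2}\Delta_j^2u}{n}\right)^u\le(4r)^{-u}.$$
The sum over $u$ and $j$ is less than $1$.
\end{proof}

Fix such a code, and a light subgraph whose point set $U$ has size $u\ge1$. A block of degree $d\ge2$ contributes at least $d-1\ge d/2$ to $f_t(U)$. So by Claim \ref{sparse}, the types with $\Delta_t^3\le n/u$ account for at most $4u$ edges in total. Each type with $\Delta_t\ge(rn/u)^{2s}$ accounts for at most $(n/\Delta_t)\Delta_t^\alpha\le u/r$ edges. If $\Delta_t^3>n/u$, then $\Delta_{t+1}=\Delta_t^{2s}\Delta_t^{6s}>(rn/u)^{2s}$. Hence at most one type remains, and it accounts for at most $u$ edges.
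\end{proof}

\subsection{Proof of Proposition \ref{product}}

We add one type at a time. Points that share an existing block will have their new blocks in different factors of a product, which gives (b). Points that use the same factor are controlled by Proposition \ref{random}, which gives (a).

\begin{proof}[Proof of Proposition \ref{product}]
Let $T=\{1,\dots,r\}$. We construct codes $Y_l$ on $\{1,\dots,l\}$, together with colourings $\chi_l$ of their points in which distinct points of a block have distinct colours. Let $Y_0$ be a single point, with any colour.

Given $Y_{l-1}$, choose $M_l\ge M$ with
\begin{equation}\label{scale}
M_l^{1/(2s)}\ge 2s|Y_{l-1}|/\eta.
\end{equation}
For each colour $\sigma$ used by $\chi_{l-1}$, Proposition \ref{random} gives an $M_l$-large code $Z_\sigma$ whose \emph{types} are the points of $Y_{l-1}$ of colour $\sigma$. Put
$$X_l=\prod_\sigma Z_\sigma,\qquad Y_l=Y_{l-1}\times X_l.$$
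For each block $b$ of $Y_{l-1}$ and each $x\in X_l$, let $b\times\{x\}$ be a block of the same type. Two points $(c,x)$ and $(c',x')$ lie in the same block of type $l$ if and only if
\begin{itemize}
\item $c=c'$,
\item $x$ and $x'$ agree outside the coordinate $\sigma=\chi_{l-1}(c)$, and
\item $x_\sigma$ and $x'_\sigma$ lie in the same block of type $c$ in $Z_\sigma$.
\end{itemize}
Finally, put $\chi_l(c,x)=(\sigma,x_\sigma)$, where $\sigma=\chi_{l-1}(c)$. The first entry separates the points of a block of type less than $l$, and the second separates the points of a block of type $l$.

Let $Y=Y_r$. When considering type $l$, we write a point of $Y$ as $(c,x,z)$ with $c\in Y_{l-1}$, $x\in X_l$ and $z\in X_{l+1}\times\dots\times X_r$.

\medskip
\emph{Proof of (a).} Let $\Gamma$ be a light subgraph of $I(Y)$ whose point set $U$ has size $u\ge1$. For $0\le l\le r$, write the points of $U$ as $(y,z)$ with $y\in Y_l$. Let $\mu_l$ be the number of values taken by $z$, and $\nu_l$ the number of values taken by $(\chi_l(y),z)$. Thus $\mu_0=\nu_0=u$ and $\mu_r,\nu_r\ge1$.

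Fix $l\ge1$. Call a triple $(\sigma,x,z)$ \emph{occupied} if $U$ contains a point $(c,x,z)$ with $\chi_{l-1}(c)=\sigma$. Call it \emph{active} if some such point is joined in $\Gamma$ to its block of type $l$. A \emph{line in direction $\sigma$} is a set of triples $(\sigma,x,z)$ in which $x_\sigma$ varies and everything else is fixed.

Each block of type $l$ belongs to one line. The edges of $\Gamma$ at the blocks belonging to a given line form a copy of a light subgraph of $I(Z_\sigma)$. The points of this subgraph correspond to the active triples of the line. So if $A_l$ is the number of active triples, Proposition \ref{random} shows that $\Gamma$ has at most $6A_l$ edges at blocks of type $l$. Note also that a line with an active triple has at least two of them.

\begin{claim}\label{telescope}
We have $A_l\le2(\nu_{l-1}-\nu_l)+2(\mu_{l-1}-\mu_l)$.
\end{claim}

\begin{proof}[Proof of Claim \ref{telescope}]
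There are $\nu_{l-1}$ occupied triples, and they have $\nu_l$ distinct images under the map $(\sigma,x,z)\mapsto(\sigma,x_\sigma,z)$. So at most $2(\nu_{l-1}-\nu_l)$ of them share their image with another occupied triple. Call the others \emph{lonely}.

Fix a value of $z$ that occurs in $U$, and define a bipartite graph $J$. One class is the set $P_z$ of those $x$ for which $(c,x,z)\in U$ for some $c$. The other class consists of the lines with this $z$ that contain an active triple. Each active triple $(\sigma,x,z)$ gives an edge joining $x$ to the line of that triple.

Suppose that the edge $(\sigma,x,z)$ lies on a cycle of $J$, and follow the cycle from $x$, starting with this edge. Passing through a line changes only the coordinate given by its direction. The first line changes the coordinate $\sigma$. The last line has a different direction, since $x$ is adjacent to only one line in each direction. Therefore some other line in direction $\sigma$ restores the coordinate $\sigma$ to $x_\sigma$, arriving at a vertex $x^*\ne x$. The triple $(\sigma,x^*,z)$ is then active and has the same image as $(\sigma,x,z)$.

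So every lonely active triple is a bridge of $J$. Lines have degree at least $2$ in $J$, so by Observation \ref{bridges} there are at most $2(|P_z|-1)$ bridges. The sum of this over $z$ is $2(\mu_{l-1}-\mu_l)$.
\end{proof}

Summing over $l$ gives $e(\Gamma)\le6\sum_lA_l\le24(u-1)$.

\medskip
\emph{Proof of (b).} Let the two types be $j<l$, and suppose that $W\cup\mathcal B$ spans no such copy. For distinct $c,c'\in Y_{l-1}$ that lie in a common block of type $j$, let
$$W_{cc'}=\{(x,z):(c,x,z)\in W\text{ and }(c',x,z)\in W\}.$$
Apply the inequality $n\le1+\binom n2$ to the number of points of $W$ in each block of type $j$. This gives
\begin{equation}\label{pairs}
|W|\le|\mathcal B|+\sum_{\{c,c'\}}|W_{cc'}|.
\end{equation}

Fix $c$ and $c'$. Their colours $\sigma$ and $\sigma'$ are distinct. Partition the pairs $(x,z)$ into \emph{boxes}, as follows. In a box, $x_\sigma$ ranges over one block $R$ of type $c$ in $Z_\sigma$, $x_{\sigma'}$ ranges over one block $R'$ of type $c'$ in $Z_{\sigma'}$, and everything else is fixed. Within a box, regard $W_{cc'}$ as the edge set of a bipartite graph with classes $R$ and $R'$, and discard the isolated vertices.

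Each remaining vertex of $R'$ corresponds to a block in $\mathcal B$ of type $l$ and size $|R|$, whose points have first entry $c$. Each remaining vertex of $R$ corresponds to such a block of size $|R'|$, whose points have first entry $c'$. An edge $(x,z)$ corresponds to a path of length $4$ between these two blocks, through $(c,x,z)$, a block of type $j$, and $(c',x,z)$. Distinct edges give internally disjoint paths. So the bipartite graph contains no $K_{s,s}$.

Let $n_1\le|R'|$ and $n_2$ be the numbers of remaining vertices in $R'$ and $R$. By the K\H{o}v\'ari--S\'os--Tur\'an theorem \cite{KST}, the number of edges is at most
$$s\,n_1+s\,n_2n_1^{1-1/s}\le s\sum_b|b|^{1-1/s},$$
where $b$ runs over the $n_1+n_2$ corresponding blocks. A block of type $l$ arises in at most one box for each pair $\{c,c'\}$, and for at most $|Y_{l-1}|$ pairs. By \eqref{scale}, the sum in \eqref{pairs} is therefore at most $\frac\eta2\sum_{b\in\mathcal B}|b|^\alpha$. Also by \eqref{scale}, every block has $|b|^\alpha\ge2/\eta$, so the same bound holds for $|\mathcal B|$. Hence $|W|\le\eta\sum_{b\in\mathcal B}|b|^\alpha$.
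\end{proof}

\subsection{Proof of Proposition \ref{attach}}

When the vertices of $T$ are far apart, the code just constructed suffices. Otherwise we treat them one at a time, which doubles the relevant distances.

\begin{proof}[Proof of Proposition \ref{attach}]
We use induction on $j$, for all $B$, $T$, $M$ and $\eta$ at once.

First let $j=0$. Let $Q_1,\dots,Q_n$ be the paths in $B$ between distinct vertices of $T$. Take $Y$ from Proposition \ref{product}, with $\eta/(2n+1)$ in place of $\eta$, and give every new vertex level $1$. Let $H\subseteq B[Y]$.

To check (G1), first delete each edge of level $1$ whose foot lies in a component of $H_0$ with fewer than $L$ vertices. Such a component contains at most one copy of a vertex of $T$, so these edges are bridges. Next delete the remaining heavy edges, which are all anchored. Finally delete the new vertices that now have degree at most $1$. The resulting graph $H'$ has $H'_0=H_0$ and $\beta(H)\le\beta(H')+a(H)$.

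Consider a component of $H'$ that contains a new vertex. It consists of new vertices and of $q$ components of $H_0$, each with at least $L$ vertices. Its edges of level $1$ correspond to the edges of a light subgraph of $I(Y)$ with at most $q$ points. By Proposition \ref{product}(a), there are at most $24(q-1)$ such edges. In passing from $H_0$ to $H'$, this component therefore raises $\beta$ by at most $24(q-1)$. By Observation \ref{phi}, it raises $\Phi$ by at least $q-1$. Since $\Phi(H')\le\Phi(H)$, we obtain (G1).

To check (G2), let $H$ be $2(\lambda+2)$-free. For a path $Q=Q_i$ of length $\ell\le\lambda$, let $W_Q$ be the set of $y\in Y$ such that the copy of $Q$ in $B_y$ lies in $H$ and both of its ends are feet of heavy edges. Then $c_\lambda(H)\le2\sum_Q|W_Q|$. Apply Proposition \ref{product}(b) to $W_Q$, with the ends of $Q$ as the two types. If it gave a copy of $K_{s,s}^{(4)}$, then replacing each point $y$ by the copy of $Q$ in $B_y$ would give $K_{s,s}^{(2\ell+4)}$ in $H$, which is impossible. Moreover, every block in $\mathcal B$ is a heavy vertex of $H$, so $\sum_{b\in\mathcal B}|b|^\alpha\le h(H)$. Thus $|W_Q|\le\eta\,h(H)/(2n+1)$, and (G2) follows.

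Now let $j\ge1$ and $T=\{t_1,\dots,t_r\}$. We may assume that $M^\alpha\ge2r/\eta$. We construct codes $Y_i$ on $\{t_1,\dots,t_i\}$, starting from a single point $Y_0$. Given $Y_{i-1}$, let $B'=B[Y_{i-1}]$, and let $T'$ be the set of copies of $t_i$ in $B'$. A path between two vertices of $T'$ must leave one copy of $B$ and enter another. It can do so only at copies of $t_1,\dots,t_{i-1}$, so its length is at least $2\cdot2^{m-j}$.

By induction, there is an $M$-large code $Z$ on $T'$ such that $B'[Z]$ has a $(2^j,\eta/2)$-good standard layering. Define a code on the point set $Y_i=Y_{i-1}\times Z$ as follows. For each block $b$ of $Y_{i-1}$ and each $z\in Z$, let $b\times\{z\}$ be a block of the same type. The blocks of type $t_i$ are the sets $\{y\}\times b$, where $b$ is a block of $Z$ whose type is the copy of $t_i$ in $B_y$. Then $Y_i$ is $M$-large and $B[Y_i]=B'[Z]$. Keep the levels already assigned within the copies of $B'$, and shift the levels of the vertices added in this step above them.

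This gives a standard layering of $G=B[Y_r]$. Split its positive levels into $r$ intervals, one for each step. Then $G^{(i)}$ is a disjoint union of copies of the graph $B'[Z]$ from step $i$. By Lemma \ref{stack}, $G$ is $(2^{j+1},\eta)$-good.
\end{proof}

\section{The problem for general girth}\label{general}

For the lower bound we use the theorem of K\"uhn and Osthus \cite{KO} in the following form. For every $D$, every graph of sufficiently large average degree has a bipartite subgraph of girth at least $6$ and minimum degree at least $D$.

\begin{proof}[Proof of Theorem \ref{bounds}]
Let $L$ be the largest power of $2$ with $32L^2<g$, so that $g\le128L^2$. A graph of girth at least $g$ contains no $K_{2,2}^{(q)}$ with $q\le8L^2$. Theorem \ref{main} with $s=2$ now gives
$$d_\chi(g)\le2+\frac{52}L\le2+\frac{600}{\sqrt g}.$$

For the lower bound, we first show that a graph of large average degree contains a subdivision, with all paths of length $2$, of another graph of large average degree. Pass to a bipartite subgraph of girth at least $6$ and minimum degree at least $D\geq 2$, with classes $A$ and $A'$ where $|A|\ge|A'|$. Keep exactly $D$ edges at each vertex of $A$, and select each vertex of $A'$ independently with probability $1/D$. A vertex of $A$ has exactly two selected neighbours with probability $\frac12(1-1/D)^{D-1}>1/6$. Each such vertex gives an edge between selected vertices, and these edges are distinct because there is no $C_4$. The expected number of edges exceeds $D/6$ times the expected number of selected vertices. So some outcome has average degree greater than $D/3$.

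Let $q$ be the least power of $2$ with $6q\ge g$, so that $2\le q<g/3$. Repeat the step above $\log_2q$ times, and then apply \cite{KO} once more. We obtain a subdivision, with all paths of length $q$, of a graph $J$ of girth at least $6$ whose average degree is as large as we wish. This subdivision has girth at least $g$. Its average degree is $2q\,e(J)/\big(|J|+(q-1)e(J)\big)$, which can be made arbitrarily close to $2+2/(q-1)>2+6/g$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cons}]
For (i), take $s=2$ and $L=64$ in Theorem \ref{main}. Then $32L^2=2^{17}$ and $2+52/L<3$.

For (ii), take $s=2$, $L\ge\max\{\gamma,156j\}$ and $g=32L^2+1$. Suppose that $H$ is a minimal subgraph of girth at least $g$ with no homomorphism to $C_{2j+1}$. Then $H$ is connected and has minimum degree at least $2$. Any two vertices of $C_{2j+1}$, equal or not, are joined by a walk of length $2j$. So $H$ has no path of length $2j$ whose inner vertices all have degree $2$. Suppress the vertices of degree $2$. This leaves a multigraph of minimum degree at least $3$ with $e'>e(H)/(2j)$ edges. Hence
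$$e(H)-|H|\ge e'/3>|H|/(6j).$$
The average degree of $H$ then exceeds $2+1/(3j)\ge2+52/L$, a contradiction.

For (iii), fix $L\ge52/\varepsilon$, and take all subgraphs of the graphs given by Theorem \ref{main} for $k=s=2,3,\dots$. The graph $K_{s,s}^{(q)}$ contains a subdivision of $K_t$ with paths of length $2q$ once $s\ge t^2$. So in a nowhere dense subclass, the members of average degree above $2+\varepsilon$ are subgraphs of only finitely many of these graphs.
\end{proof}

\appendix
\section{Useful observations}\label{app}

Deleting an edge lowers $\beta$ by at most $1$. Deleting a bridge, or a vertex of degree at most $1$, leaves $\beta$ unchanged. We also use the following two facts.

\begin{obs}\label{phi}
If $H'\subseteq H$, then $\Phi(H')\le\Phi(H)\le|H|/L$. If a connected graph $C$ contains disjoint connected subgraphs $C_1,\dots,C_q$, each with at least $L$ vertices, then $\Phi(C)\ge\sum_i\Phi(C_i)+q-1$.
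\end{obs}

\begin{proof}[Proof of Observation \ref{phi}]
The function $x\mapsto\max\{x/L-1,0\}$ is nondecreasing, superadditive and at most $x/L$ for $x\ge0$. This gives the first statement. The second follows from $|C|/L-1\ge\sum_i(|C_i|/L-1)+q-1$.
\end{proof}

\begin{obs}\label{bridges}
Let $J$ be a bipartite graph with classes $P\neq\emptyset$ and $P'$, in which every vertex of $P'$ has degree at least $2$. Then $J$ has at most $2(|P|-1)$ bridges.
\end{obs}

\begin{proof}[Proof of Observation \ref{bridges}]
A maximal forest in $J$ contains every bridge. Delete those of its leaves that lie in $P'$. No bridge is lost, because a second edge of $J$ at such a leaf closes a cycle through the deleted edge. If $f$ edges and $n$ vertices of $P'$ remain, then $2n\le f\le|P|+n-1$. Hence $f\le2(|P|-1)$.
\end{proof}

\end{document}
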